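\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\prune}{prune}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\Ot}{\tilde{O}}

\title{Fully Dynamic Sparse Cuts and Expansion Certificates\\ with $\Ot(1/\phi^2)$ Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

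\begin{document}
\maketitle

\begin{abstract}
Expander pruning preserves most of a $\phi$-expander while edges are deleted, and Meierhans, Probst Gutenberg and Saranurak showed how to do this in $\Ot(1/\phi^2)$ worst-case time per deletion.\footnote{$\Ot(\cdot)$ hides factors polylogarithmic in the number of vertices $n$.} Pruning does not reveal whether the graph has really stopped being an expander. To our knowledge, every fully dynamic algorithm for that question has super-polylogarithmic update time, even for constant $\phi$.

We solve the fully dynamic problem with $\Ot(1/\phi^2)$ worst-case update time. Starting from any graph, and under any sequence of insertions and deletions, our algorithm either shows a $\phi$-sparse cut or reports that the graph is an $\Omega(\phi/\log n)$-expander. The cut is approximately the most balanced one. The loss of $O(\log n)$ is that of the static cut-matching game, and the algorithm works against an adversary that sees its whole state.

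The result extends to directed graphs with loss $O(\log^2 n)$. We know of no earlier fully dynamic algorithm in that setting, where a polynomial dependence on $1/\phi$ is necessary under the OMv conjecture. Our main tool is a short deterministic data structure that maintains a flow in worst-case time without batching.
\end{abstract}

\tableofcontents

\section{Introduction}

A graph is an expander if no set of vertices can be split off by removing few edges. For $S\subseteq V$, let $\mu(S)=\min\{\vol(S),\vol(V\setminus S)\}$, and let $\out(S)$ and $\inn(S)$ count the edges leaving and entering $S$. In an undirected graph, both count the edges of the cut. We call $S$ \emph{$\phi$-sparse} if
\[
\min\{\out(S),\inn(S)\}\le \phi\cdot\mu(S).
\]
Sets with $\mu(S)=0$, such as $\emptyset$, are \emph{trivial}. The conductance $\Phi(G)$ is the least $\phi$ for which some non-trivial set is $\phi$-sparse, and $G$ is a $\phi$-expander if $\Phi(G)\ge\phi$.

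Dynamic algorithms usually handle expanders by \emph{pruning} \cite{NSW17,SW19}: as edges are deleted from a $\phi$-expander, one grows a small set of vertices whose removal restores expansion. Meierhans, Probst Gutenberg and Saranurak \cite{MPS25} achieved $\Ot(1/\phi^2)$ worst-case update time and recourse for this task. However, pruning needs an expander to start from, and it supports only a limited number of deletions and no insertions. Its guarantee is also one-sided, since a non-empty pruned set is no evidence of a sparse cut. This leaves the basic question about expansion in a changing graph unanswered.

\begin{question}\label{q:main}
Under arbitrary edge insertions and deletions, can one maintain either a $\phi$-sparse cut or the guarantee $\Phi(G)\ge\phi/\polylog(n)$ in $\poly(\log n/\phi)$ worst-case time per update?
\end{question}

Periodic recomputation does not suffice. It detects cuts of large volume, but a single update can create or repair a sparse cut of small volume.

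The known algorithms use hierarchies of vertex sparsifiers. The expander hierarchy of Goranci, R\"acke, Saranurak and Tan \cite{GRST21} approximates conductance within a factor $n^{o(1)}$ in $n^{o(1)}$ update time, and \cite{BCK24} extends it to weighted graphs. Goranci, Henzinger, Kiss, Momeni and Z\"ocklein \cite{GHK26} obtain a polylogarithmic approximation of the closely related sparsest cut value in $\Ot(n^{\epsilon})$ amortized time. These bounds do not improve when $\phi$ is constant. Expansion testing has also been studied in dynamic parallel complexity \cite{DTV20}.

The hierarchies are limited to undirected graphs. For directed graphs, pruning and expander decompositions are available under deletions, with amortized bounds \cite{BPS20,HKPW23,SP24}.

\begin{question}\label{q:dir}
Can the conductance of a fully dynamic directed graph be approximated efficiently?
\end{question}

\paragraph{Our Contribution.} We answer both questions with the update time that \cite{MPS25} achieves for pruning. Throughout, $\alpha=O(\log n)$ for undirected graphs and $\alpha=O(\log^2 n)$ for directed graphs.

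\begin{theorem}\label{thm:main}
Let $G$ be a directed or undirected graph with $m$ initial edges that undergoes edge insertions and deletions, and let $\phi\in(0,1]$. There is a randomized algorithm with initialization time $\Ot(m/\phi)$ and worst-case update time $\Ot(1/\phi^2)$ that maintains a set $S\subseteq V$ such that
\begin{enumerate}
\item $S$ is $\phi$-sparse, and
\item every $(\phi/\alpha)$-sparse set $X$ has $\mu(X)\le\alpha\cdot\mu(S)$. In particular, $\Phi(G)>\phi/\alpha$ if $S$ is trivial.
\end{enumerate}
The time bounds and the first item always hold. The second item holds at each time with high probability, even against an adversary that sees the entire state of the algorithm.
\end{theorem}

The algorithm reports $\mu(S)$, tests membership in $S$ in $\Ot(1)$ time, and lists $S$ in $\Ot(|S|+1/\phi)$ time. Randomness is used only by a static cut player, and $\alpha$ is within a constant factor of the approximation ratio of that player's cut-matching game. Better cut players, such as the directed one of \cite{LTW24}, can be substituted.

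\paragraph{Approximating Conductance.} Running Theorem~\ref{thm:main} at several thresholds gives the following.

\begin{corollary}\label{cor:cond}
For any $\phi_0\in(0,1]$, one can maintain a non-trivial cut of conductance at most $\max\{\phi_0,2\alpha\Phi(G)\}$, with high probability, in $\Ot(1/\phi_0^2)$ worst-case time per update.
\end{corollary}

For undirected graphs this is an $O(\log n)$-approximation in polylogarithmic time as long as $\Phi(G)\ge1/\polylog(n)$, and in $n^{o(1)}$ time as long as $\Phi(G)\ge n^{-o(1)}$.

\paragraph{Pruning Relative to the Optimum.} Known pruning bounds are stated in terms of the number of deletions, however harmless those were. Our algorithm instead competes with the best pruning of the current graph. Let $\prune_\phi(G)$ be the least volume of a set whose removal leaves a $\phi$-expander, with volumes measured in $G$.

\begin{corollary}\label{cor:prune}
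The set $S$ of Theorem~\ref{thm:main} satisfies
\[
\tfrac{1}{6\alpha}\prune_{\phi/(2\alpha)}(G)\le\mu(S)\le2\prune_{2\phi}(G).
\]
The algorithm also maintains a set $P$ with $\vol(P)\le4\alpha\prune_{2\phi}(G)$ such that no non-trivial $X\subseteq V\setminus P$ with $\vol(X)\le\vol(V)/2$ is $(\phi/\alpha)$-sparse in $G$.
\end{corollary}

Thus $V\setminus P$ is a \emph{nearly expander} in the sense of \cite{SW19}. Unlike in \cite{MPS25}, its expansion is measured in $G$ and not in $G[V\setminus P]$, and we do not bound the recourse of $P$.

\paragraph{The Dependence on $\phi$.} For directed graphs, the form of our time bound cannot be improved. This follows from the usual hardness argument for strong connectivity.

\begin{theorem}\label{thm:lb}
Assume the OMv conjecture and let $\eta>0$. No algorithm with polynomial preprocessing time and amortized update time $n^{o(1)}\phi^{-1/2+\eta}$ distinguishes $\Phi(G)=0$ from $\Phi(G)>\phi$ in a fully dynamic directed graph.
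\end{theorem}

We do not resolve two larger questions. The first is whether polylogarithmic approximation and update time are possible in undirected graphs for every $\phi$. For polynomially small $\phi$, the algorithms of \cite{GRST21,GHK26} can be faster than ours. The second is the question motivating \cite{MPS25}, namely deterministic connectivity with polylogarithmic worst-case update time. It has been reduced to a static derandomization problem \cite{MP25,MPY26}, and our algorithm needs randomness at a similar point.

\section{Overview}

\paragraph{Review: Witnesses with Fake Edges.} The cut-matching game \cite{KRV09} certifies expansion by embedding a sparse expander $W$ into $G$ with congestion $\Ot(1/\phi)$. If a few edges of $W$ cannot be embedded, one declares them \emph{fake} \cite{CK19,CGL20}. The outcome is either a balanced sparse cut or a witness with few fake edges. A balanced sparse cut stays sparse for $\tilde\Omega(\phi m)$ updates, which is enough time to recompute, so we focus on the witness. Deleting an edge of $G$ breaks $\Ot(1/\phi)$ further witness edges. Tracking damage through a witness is also the approach of \cite{HKPW23,SP24}.

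\paragraph{One Flow Problem with Two Useful Outcomes.} We never repair the witness. Instead, every broken witness edge puts supply on its tail, and so does each endpoint of an inserted edge. Every vertex is a small sink in proportion to its degree.

Suppose the supply can be routed with congestion $\Ot(1/\phi)$. Any small set sends many witness edges across its cut. Either most of them are intact, or the set holds much supply that has to leave it. In both cases the cut is large.

Suppose the supply cannot be routed. The witness has polylogarithmic degree, so the supply at a vertex is at most $\Ot(1)$ times its degree. Hence a bottleneck for the flow is a sparse cut of the current graph. This implication fails for the flow problem used in pruning, which places $\Theta(1/\phi)$ supply on each deleted edge.

\paragraph{Maintaining the Flow without Batching.} The remaining task is to maintain this flow while supplies rise and fall and edges come and go. Bounded-height push-relabel \cite{HRW17,SW19} relies on labels that only increase, and \cite{MPS25} obtains worst-case bounds from a hierarchy of batches. We maintain a local optimality condition instead. Each edge endpoint has a \emph{height}, equal to the amount of flow it has absorbed and capped at $H=\Ot(1/\phi)$. If the heights at the two ends of an edge differ by at least two, then the edge is essentially saturated in the downhill direction.

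Restoring such a condition along a downhill chain is an idea from dynamic edge orientation \cite{KKPS14,SW20,CCH24}, and flow by local balancing goes back to \cite{AL93}. Capped potentials are used for deletion-only pruning in \cite{PSZZ26}. Two further points give our time bound.

First, a vertex spreads its load evenly over its edge endpoints. Absorbing one unit then affects a single edge, whatever the degree. This is a variant of the round-robin scheme of \cite{SW20}.

Second, moving units one at a time would cost $\Ot(1/\phi^3)$ per update, so we move \emph{packets} of up to $b=\Ot(1/\phi)$ units. We loosen the capacity constraints by $b$ so that a packet never has to split. At each step the packet either moves downhill or drops one unit, which raises it by at most one level. It is therefore used up after $O(H+b)$ steps. One update creates $\Ot(1/\phi)$ packets.

\paragraph{Reading Off the Cut.} If some vertex reaches the cap $H$, ball growing over the heights finds a sparse level set. All unabsorbed supply lies in this set, and its amount is at most proportional to the volume of the set. So the certificate can fail only for cuts of comparable or smaller volume, which gives the balance guarantee.

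\section{Preliminaries}

\paragraph{Graphs.} We work with directed multigraphs without loops on a fixed set $V$ of $n$ vertices. The degree $\deg(v)$ counts edges in both directions, and $\vol(S)=\sum_{v\in S}\deg(v)$. We assume that $\vol(V)\le M$ at all times for a known $M=\poly(n)$, and that $\phi\ge1/\poly(n)$. Isolated vertices are not stored. Each edge has two \emph{slots}, one at each endpoint, which we call \emph{partners}. So $S$ owns exactly $\vol(S)$ slots. An edge that is deleted and inserted again counts as a new edge.

An undirected graph is represented by replacing each edge with two opposite edges. This doubles all volumes, so we run the directed algorithm with $\phi/2$ in place of $\phi$.

\paragraph{Flows.} Given supplies $s\in\mathbb{Z}^V$ and a flow $f\in\mathbb{Z}^E_{\ge0}$, the \emph{load} of $v$ is
\[
x(v)=s(v)+\sum_{e\text{ enters }v}f(e)-\sum_{e\text{ leaves }v}f(e).
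\]
Loads may be negative. We write $x(S)=\sum_{v\in S}x(v)$ and $\|x^+\|_1=\sum_v\max\{x(v),0\}$.

\paragraph{The Cut-Matching Game.} The game is played on an even number $N$ of nodes. In each round, the cut player chooses a bisection $(A,B)$. The matching player then adds a perfect matching directed from $A$ to $B$ and one directed from $B$ to $A$. We call the added edges \emph{arcs} and their union $W$.

\begin{fact}[\cite{Lou10,OSVV08}]\label{fct:game}
There are randomized cut players that use $O(\log^2N)$ rounds and $\Ot(N)$ time and have the following guarantee against every matching player. With probability $1-N^{-\Omega(1)}$, at least $\psi\min\{|X|,N-|X|\}$ arcs leave every node set $X$. Here $\psi=1/2$ in general \cite{Lou10}, and $\psi=\Omega(\log N)$ if in each round the second matching is the reversal of the first \cite{OSVV08}.
\end{fact}

We always take the union of $O(\log n/\log N)$ independent games, so the failure probability is $n^{-C}$ for any desired constant $C$. The total number of rounds is $r=O(\log n\log N)$, and every node has in-degree and out-degree $r$. Fix an integer $\lambda\ge1$ that bounds $r/\psi$ for all $N\le M$. We can take $\lambda=O(\log^2n)$ in general and $\lambda=O(\log n)$ in the symmetric case. We say that $W$ is \emph{expanding} if at least $(r/\lambda)\min\{|X|,N-|X|\}$ arcs leave every node set $X$.

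\section{Worst-Case Flow Maintenance via Local Balancing}

This section is deterministic and makes no assumption on the graph.

\begin{theorem}[Flow Maintenance]\label{thm:flow}
Fix positive integers $H$ and $b\le c$. There is a data structure that is initialized with an $m$-edge graph and $s=0$, $f=0$ in time $\Ot(m+H)$, and that supports edge insertions, edge deletions and changes of a supply $s(v)$ by an integer $\Delta$. An isolated vertex must have zero supply when an edge is inserted at it.

The data structure maintains an integral flow with $0\le f(e)<2c$, and a level $\ell(v)\in\{0,\dots,H\}$ for each non-isolated vertex, such that after every operation:
\begin{enumerate}
\item[(F1)] If $\ell(v)\ge1$, then $x(v)\ge\ell(v)\deg(v)$. If $\ell(v)<H$, then $x(v)\le H\deg(v)$.
\item[(F2)] For each edge $e=(u,v)$: if $\ell(u)\ge\ell(v)+3$, then $f(e)\ge c$, and if $\ell(v)\ge\ell(u)+3$, then $f(e)<b$.
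\item[(F3)] The operation increased $\|x^+\|_1$ by at most $\max\{\Delta,0\}$ if it was a supply change, and by at most $2c+2H$ if it was an edge update.
\end{enumerate}
It also maintains the list and the total volume of the vertices on each level. A supply change takes time $\Ot((1+|\Delta|/b)(H+b))$ and an edge update takes time $\Ot((1+(c+H)/b)(H+b))$, both in the worst case.
\end{theorem}

\subsection{Data Structure Description}

Each slot $p$ has a height $h(p)\in\{0,\dots,H\}$, and each vertex $v$ has an overflow $y(v)\in\mathbb{Z}$. All of these start at zero. The level $\ell(v)$ is the least height of a slot of $v$. The \emph{stored load} and the \emph{defect} of $v$ are
\[
\hat x(v)=y(v)+\sum_{p\text{ slot of }v}h(p)\qquad\text{and}\qquad x(v)-\hat x(v).
\]
All defects are zero between operations.

An edge $e$ is \emph{open} from its tail slot to its head slot if $f(e)<c$. It is open from its head slot to its tail slot if $f(e)\ge b$. To \emph{send} $q\le b$ units in an open direction means to increase $f(e)$ by $q$ in the first case and to decrease it by $q$ in the second. This preserves $0\le f(e)<c+b\le2c$.

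\begin{invariant}\label{inv}
The following hold at all times.
\begin{enumerate}
\item[(I1)] Heights of slots of the same vertex differ by at most one.
\item[(I2)] If $y(v)>0$, all slots of $v$ have height $H$. If $y(v)<0$, all slots of $v$ have height $0$.
\item[(I3)] If $p,p'$ are partners and $h(p)\ge h(p')+2$, their edge is not open from $p$ to $p'$.
\end{enumerate}
\end{invariant}

Each operation first makes a local change that preserves the invariant and creates defects at no more than two vertices.
\begin{itemize}
\item \underline{Supply change:} Add $\Delta$ to $s(v)$.
\item \underline{Deletion:} Remove the edge, its flow and its two slots.
\item \underline{Insertion:} Give each new slot the current level of its vertex as its height, or height $0$ if the vertex was isolated. Set $f(e)=c$ if the tail slot is higher than the head slot, and $f(e)=0$ otherwise.
\end{itemize}
It then splits each defect into as few packets of size $q\le b$ as possible. It calls \textsc{Deposit} on each packet of a positive defect and \textsc{Withdraw} on each packet of a negative defect (Algorithm~\ref{alg}).

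\begin{algorithm}[ht]
\caption{Processing one packet of size $1\le q\le b$}\label{alg}
\DontPrintSemicolon
\SetKwProg{Proc}{Procedure}{}{}
\Proc{\textsc{Deposit}$(v,q)$}{
\While{$q>0$}{
\lIf{$y(v)<0$}{$y(v)\gets y(v)+1$; $q\gets q-1$}
\lElseIf{no slot of $v$ has height below $H$}{$y(v)\gets y(v)+q$; $q\gets0$}
\Else{
Let $p$ be a lowest slot of $v$, and $p'$ its partner.\;
\uIf{$h(p')<h(p)$ and their edge is open from $p$ to $p'$}{send $q$ units from $p$ to $p'$; $v\gets$ the vertex of $p'$}
\lElse{$h(p)\gets h(p)+1$; $q\gets q-1$}
}}}
\Proc{\textsc{Withdraw}$(v,q)$}{
\While{$q>0$}{
\lIf{$y(v)>0$}{$y(v)\gets y(v)-1$; $q\gets q-1$}
\lElseIf{no slot of $v$ has height above $0$}{$y(v)\gets y(v)-q$; $q\gets0$}
\Else{
Let $p$ be a highest slot of $v$, and $p'$ its partner.\;
\uIf{$h(p')>h(p)$ and their edge is open from $p'$ to $p$}{send $q$ units from $p'$ to $p$; $v\gets$ the vertex of $p'$}
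\lElse{$h(p)\gets h(p)-1$; $q\gets q-1$}
}}}
\end{algorithm}

\subsection{Analysis of Flow Maintenance}

\begin{claim}\label{clm:inv}
Both procedures preserve Invariant~\ref{inv}. \textsc{Deposit}$(v,q)$ lowers the defect of $v$ by $q$, \textsc{Withdraw}$(v,q)$ raises it by $q$, and neither has a net effect on any other defect.
\end{claim}
\begin{proof}
Consider an iteration of \textsc{Deposit}. The two branches that change $y(v)$ preserve (I2) and do not affect (I1) or (I3). In the remaining case, $y(v)\ge0$ and some slot has height below $H$, so $y(v)=0$ by (I2).

If the packet is sent, the edge was open from $p$ to $p'$ and $h(p')<h(p)$. By (I3), $h(p)=h(p')+1$. So (I3) places no condition on this edge, whatever its new flow.

If $h(p)$ is raised, (I1) survives because $p$ was lowest, and (I2) survives because $y(v)=0$. The only condition in (I3) that can newly apply is the one from $p$ to $p'$. If it applies, then $h(p')<h(p)$ held before the change. Since the packet was not sent, the edge is not open in that direction, as required.

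Each unit added to $y$ or $h$ lowers the defect of the current vertex by one. Sending moves $q$ units of defect from the current vertex to the next one. This gives the stated net effect.

The argument for \textsc{Withdraw} is the same with the order of heights and the direction of sending reversed.
\end{proof}

\begin{claim}\label{clm:packet}
Each call takes $O(H+b)$ time.
\end{claim}
\begin{proof}
At most $b$ iterations decrease $q$. In \textsc{Deposit}, each of them raises the level of the current vertex by at most one. Every other iteration sends the packet to a vertex of level at most $h(p')<h(p)=\ell(v)$. Levels lie in $[0,H]$, so there are at most $H+b$ such iterations. For \textsc{Withdraw}, use the greatest slot height of the current vertex in place of its level.

Each vertex keeps its slots in two lists, according to the parity of their height. By (I1), all slots in a list have the same height, so a lowest or highest slot is found in constant time. A change of one height changes at most one level, so the lists and volumes of the levels are also updated in constant time.
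\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Supply changes and deletions clearly preserve the invariant. For an insertion, the choice of heights preserves (I1) and (I2). Here we use that an isolated endpoint has $y(v)=x(v)=s(v)=0$. The choice of $f(e)$ gives (I3) for the new edge. The defects created by an edge update have absolute value at most $2c+H$. Claims~\ref{clm:inv} and~\ref{clm:packet} show that they are cleared within the stated time, and likewise for supply changes.

So $x=\hat x$ after each operation. By (I2), $\ell(v)\ge1$ implies $y(v)\ge0$, and $\ell(v)<H$ implies $y(v)\le0$. This proves (F1). If two adjacent vertices differ in level by at least three, then by (I1) the slots of their edge differ in height by at least two. So (I3) gives (F2).

For (F3), note that stored loads grow only through new slots and deposits, and a deposit of $q$ adds $q$ in total. A supply change deposits $\max\{\Delta,0\}$. An insertion adds at most $2H$ through its slots and deposits at most $c$. A deletion deposits at most $2c+H$ at the tail and at most $H$ at the head.
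\end{proof}

\subsection{Extracting a Level Cut}

Let $L_t$ be the set of non-isolated vertices of level at least $t$.

\begin{lemma}[Level Cut]\label{lem:level}
Suppose that $H$ is divisible by $4$ and $H\ge(16/\phi)\log_2(2M)$. Suppose also that, for some $\rho\ge b$, we have $8\rho/\phi\le c\le9\rho/\phi$ and $0\le s(v)\le\rho\deg(v)$ for all $v$. Then in time $O(H)$ we can select a set $L$, either empty or of the form $L_t$, such that
\begin{enumerate}
\item[(a)] $\out(L)\le\phi\vol(L)$,
\item[(b)] $\vol(L)\le2\|x^+\|_1/H$, and
\item[(c)] every $X\subseteq V$ satisfies $s(X)\le H\vol(X)+2c\cdot\out(X)+x(X\cap L)$ and $x(X\cap L)\le7\rho\vol(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $L_H=\emptyset$, take $L=\emptyset$. Otherwise, one of the $H/4$ values $t=H,H-2,\dots,H/2+2$ satisfies
\[
\vol(L_{t-2}\setminus L_t)\le\tfrac{\phi}{4}\vol(L_t),
\]
since otherwise $\vol(L_{H/2})>(1+\phi/4)^{H/4}\ge2M$. Take $L=L_t$. By (F1), each $v\in L$ has $x(v)\ge(H/2)\deg(v)>0$, which proves (b).

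Call an edge with exactly one endpoint in $L$ \emph{near} if its other endpoint lies in $L_{t-2}$, and \emph{steep} otherwise. Let $d_{\rm in}$ and $d_{\rm out}$ count the near edges that enter and leave $L$, so that $d_{\rm in}+d_{\rm out}\le(\phi/4)\vol(L)$. Let $a$ count the steep edges that leave $L$. By (F2), each of these carries at least $c$, and each steep edge entering $L$ carries less than $b$. Summing the definition of load over $L$ gives
\[
x(L)+ca\le s(L)+b\vol(L)+2c\,d_{\rm in}\le2\rho\vol(L)+2c\,d_{\rm in}.
\]
Since $x(L)\ge0$, we get
\[
\out(L)=a+d_{\rm out}\le\frac{2\rho}{c}\vol(L)+2d_{\rm in}+d_{\rm out}\le\Big(\frac\phi4+\frac\phi2\Big)\vol(L),
\]
which proves (a). Since $a\ge0$, we also get $x(L)\le(2\rho+c\phi/2)\vol(L)\le7\rho\vol(L)$. Loads in $L$ are positive, so the second part of (c) follows.

Finally, in both cases every vertex outside $L$ has $x(v)\le H\deg(v)$. This holds by (F1), or because $v$ is isolated and has zero supply. Hence $x(X)\le H\vol(X)+x(X\cap L)$. Also $s(X)\le x(X)+2c\cdot\out(X)$, because every edge carries less than $2c$. This proves the first part of (c).
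\end{proof}

\section{Dynamic Sparse Cuts via a Damaged Witness}

In this section we handle a limited number of updates to a snapshot $G_0$ with $N\ge2$ slots. We fix
\[
\alpha=224\lambda,\qquad\delta=\frac{1}{128\lambda},\qquad\varepsilon=\frac{\phi\delta}{16}=\frac{\phi}{2048\lambda}.
\]

\begin{theorem}[One Epoch]\label{thm:epoch}
There is an algorithm that is initialized on $G_0$ in time $\Ot(N/\phi)$ and processes up to $\varepsilon N$ edge insertions and deletions, each in time $\Ot(1/\phi^2)$. It maintains a $\phi$-sparse set $S$ and a set $P$ with $\vol(P)\le2\alpha\mu(S)$. With high probability over the initialization, the following hold throughout and for all update sequences simultaneously:
\begin{enumerate}
\item every $(\phi/\alpha)$-sparse set $X$ has $\mu(X)\le\alpha\mu(S)$;
\item no non-trivial $X\subseteq V\setminus P$ with $\vol(X)\le\vol(V)/2$ is $(\phi/\alpha)$-sparse.
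\end{enumerate}
\end{theorem}

\subsection{Computing a Witness}

The static step is standard. We include a proof to fix the parameters.

\begin{definition}[Witness]
A \emph{witness} for $G_0$ is a directed graph $W$ on the slots of $G_0$ in which all in-degrees and out-degrees equal $r$. Each arc is either \emph{fake} or has a simple path in $G_0$ from the vertex of its tail to the vertex of its head. At most $2\delta rN$ arcs are fake, and each edge of $G_0$ lies on at most $\kappa=10r/\phi$ paths.
\end{definition}

\begin{lemma}\label{lem:witness}
In time $\Ot(N/\phi)$ we can compute either a set $S_0$ with $\mu(S_0)>\delta N$ and $\out(S_0)\le(\phi/2)\mu(S_0)$, or a witness. The probability that we return a witness that is not expanding is at most $n^{-C}$.
\end{lemma}
\begin{proof}
We play the cut-matching game on the slots. To match $A$ to $B$, let each slot in $A$ supply one unit at its vertex and let each slot in $B$ absorb one unit. Give all edges capacity $c_0=\lceil4/\phi\rceil\le5/\phi$, and put $D=\lceil c_0/\delta\rceil$. Run Dinitz's algorithm \cite{Din70} until no residual path of at most $D$ edges leads from unused supply to an unused sink.

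There are $O(D)$ phases, each costing $O(N)$ plus the lengths of its augmenting paths. There are at most $N/2$ augmentations, each of length $O(D)$. So computing the flow and decomposing it into simple paths takes $O(ND)=\Ot(N/\phi)$ time.

If at most $\delta N$ slots of $A$ are unmatched, complete the matching with fake arcs. Otherwise, let $R_i$ be the set of vertices within residual distance $i$ of unused supply. For $0\le i\le D$, the set $R_i$ owns all unmatched slots of $A$ and no unmatched slot of $B$, so $\mu(R_i)>\delta N$. Some $i<D$ satisfies
\[
\vol(R_{i+1}\setminus R_i)\le N/D\le\mu(R_i)/c_0.
\]
Let $d_{\rm out}$ count the unsaturated edges leaving $R_i$, and let $d_{\rm in}$ count the edges that carry flow into $R_i$. All of these have an endpoint in $R_{i+1}\setminus R_i$, so $d_{\rm in}+d_{\rm out}\le\mu(R_i)/c_0$. The net flow out of $R_i$ is at most the supply inside and at most the sink capacity outside, hence at most $\mu(R_i)$. So at most $\mu(R_i)/c_0+d_{\rm in}$ saturated edges leave $R_i$. Therefore $\out(R_i)\le2\mu(R_i)/c_0\le(\phi/2)\mu(R_i)$, and we return $S_0=R_i$.

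The matching from $B$ to $A$ is found in the same way. If $G_0$ represents an undirected graph, we instead reverse the first matching and its paths. Each round adds at most $2\delta N$ fake arcs and at most $2c_0\le10/\phi$ paths through each edge. If all $r$ rounds finish, we have a witness, and the probability bound follows from Fact~\ref{fct:game}.
\end{proof}

\subsection{The Dynamic Algorithm}

We run Lemma~\ref{lem:witness} on $G_0$. If it returns a set $S_0$, we output $S=S_0$ and $P=V$ for the whole epoch, and only update $\mu(S_0)$. Otherwise we proceed as follows.

\paragraph{Damage.} A slot of the current graph is \emph{old} if it belongs to $G_0$, and \emph{new} otherwise. An arc of $W$ is \emph{broken} if it is fake, if an edge of its path has been deleted, or if one of its two end slots has been deleted. The \emph{damage} of an old slot is the number of broken arcs leaving it, and the damage of a new slot is $r$. Let $\sigma(v)$ be the total damage of the current slots of $v$. Then $0\le\sigma(v)\le r\deg(v)$.

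\paragraph{The Flow Instance.} We run Theorem~\ref{thm:flow} on the current graph with supplies $s=b\sigma$, where
\[
H=4r\left\lceil\frac4\phi\log_2(2M)\right\rceil,\qquad b=\frac{4\lambda H}{r},\qquad\rho=rb=4\lambda H,\qquad c=\left\lceil\frac{8\rho}{\phi}\right\rceil.
\]
We forward each edge update first and adjust the supplies afterwards. An isolated vertex has zero supply at the start of each update, as the theorem requires. At the end of each update the hypotheses of Lemma~\ref{lem:level} hold, and we select its set $L$.

Reversing all arcs and paths turns $W$ into a witness for the reverse of $G_0$. Since $W$ is Eulerian, its reversal is expanding whenever $W$ is. We run a second copy of the construction on the reversed graph and obtain a set $L'$.

\paragraph{Output.} We let $S$ be whichever of $L$ and $L'$ has larger volume, and we let $P=L\cup L'$.

\subsection{Analysis of One Epoch}

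Let $k\le\varepsilon N$ be the number of updates so far. Cuts and volumes refer to the current graph, whose volume lies in $[N-2k,N+2k]$. The three claims below concern the case where a witness was returned.

\begin{claim}\label{clm:damage}
If $W$ is expanding, then every $X\subseteq V$ with $\vol(X)\le\vol(V)/2$ satisfies
\[
\kappa\out(X)+\sigma(X)\ge\frac{r}{2\lambda}\vol(X).
\]
\end{claim}
\begin{proof}
Let $Y$ be the set of old slots that $X$ currently owns. We have $|Y|\le N/2+k\le2N/3$, so at least $\frac{r}{2\lambda}|Y|$ arcs of $W$ leave $Y$. The broken ones are counted in the damage of $Y$. An unbroken one ends in an existing old slot outside $Y$, and hence at a vertex outside $X$. Its path still exists and leaves $X$, so there are at most $\kappa\out(X)$ such arcs. Each of the $\vol(X)-|Y|$ new slots of $X$ adds $r\ge\frac{r}{2\lambda}$ to $\sigma(X)$.
\end{proof}

\begin{claim}\label{clm:small}
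We have $\vol(L)\le\vol(V)/2$, and $L$ is $\phi$-sparse. The same holds for $L'$.
\end{claim}
\begin{proof}
The initial supply is at most $b\cdot2\delta rN=2\delta\rho N$. An insertion adds $2\rho$ supply. A deletion breaks at most $\kappa$ arcs through their paths and at most $2r$ arcs through their heads. Arcs whose tail slot was deleted add no supply. So the supply increases in one update total at most $b(\kappa+2r)\le12\rho/\phi$. Moreover, $2c+2H\le19\rho/\phi$. By (F3),
\[
\|x^+\|_1\le2\delta\rho N+31k\rho/\phi.
\]
Lemma~\ref{lem:level}(b) and $\rho=4\lambda H$ now give
\[
\vol(L)\le8\lambda\,(2\delta N+31k/\phi)\le N/8+N/8\le\vol(V)/2.
\]
Hence $\mu(L)=\vol(L)$, and $L$ is $\phi$-sparse by Lemma~\ref{lem:level}(a). The same argument applies in the reversed graph.
\end{proof}

\begin{claim}\label{clm:cert}
Suppose $W$ is expanding, $0<\vol(X)\le\vol(V)/2$ and $\out(X)\le(\phi/\alpha)\vol(X)$. Then $X\cap L\ne\emptyset$ and $\vol(X)\le56\lambda\vol(L)$. The same holds with $\inn$ and $L'$ in place of $\out$ and $L$.
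\end{claim}
\begin{proof}
Multiply Claim~\ref{clm:damage} by $b$, use $rb/(2\lambda)=2H$, and apply Lemma~\ref{lem:level}(c):
\[
2H\vol(X)\le b\kappa\out(X)+s(X)\le(b\kappa+2c)\out(X)+H\vol(X)+x(X\cap L).
\]
We have $b\kappa+2c\le28\rho/\phi=112\lambda H/\phi$. Since $\alpha=224\lambda$, the first term on the right is at most $(H/2)\vol(X)$. It follows that
\[
0<\tfrac H2\vol(X)\le x(X\cap L)\le7\rho\vol(L)=28\lambda H\vol(L).
\]
The second statement is the first one in the reversed graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:epoch}]
Suppose first that Lemma~\ref{lem:witness} returned $S_0$, and let $\mu_0>\delta N$ be the value of $\mu(S_0)$ in $G_0$. Then $k\le\phi\mu_0/16$. In the current graph,
\[
\out(S_0)\le\phi\mu_0/2+k\le\tfrac{9}{16}\phi\mu_0\qquad\text{and}\qquad\mu(S_0)\ge\mu_0-2k\ge\tfrac78\mu_0.
\]
So $S_0$ is $\phi$-sparse. Also $\vol(V)\le2N\le\frac{16}{7\delta}\mu(S_0)\le2\alpha\mu(S_0)$. This bounds $\vol(P)$, and it proves the first item because $\mu(X)\le\vol(V)/2$. The second item is vacuous.

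Suppose now that a witness was returned. By Claim~\ref{clm:small}, $S$ is $\phi$-sparse and $\vol(P)\le2\mu(S)$. Sparsity and $\mu$ are invariant under complementation, so in the first item we may assume $\vol(X)\le\vol(V)/2$. Both items then follow from Claim~\ref{clm:cert} whenever $W$ is expanding. That event does not depend on the updates.

It remains to bound the time. We have $H,b=\Ot(1/\phi)$ and $(c+H)/b=\Ot(1/\phi)$. Initialization runs Lemma~\ref{lem:witness}, stores for each edge the arcs whose paths use it, and makes $\Ot(N)$ supply changes of size $b$. This takes $\Ot(N/\phi)$ time. An update finds the newly broken arcs from these lists and from the arcs at the deleted slots. It then makes one edge update and $O(\kappa+r)=\Ot(1/\phi)$ supply changes of size $b$ in each flow instance, and selects $L$ and $L'$. By Theorem~\ref{thm:flow} and Lemma~\ref{lem:level}, this takes $\Ot(1/\phi^2)$ time.
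\end{proof}

\section{Worst-Case Update Time for Unbounded Update Sequences}

We remove the limit on the number of updates by rebuilding in the background.

\paragraph{Data structure description.} One update to $G$ consists of at most two directed edge updates, which covers the undirected case. Let $N_t$ be the volume after $t$ updates. Define
\[
t_0=0,\qquad\tau_j=1+\lfloor\varepsilon N_{t_j}/8\rfloor,\qquad t_{j+1}=t_j+\tau_j.
\]
Two workers alternate, and each keeps its own copy of the graph. At time $t_j$, worker $j\bmod2$ freezes its copy and starts instance $j$ of Theorem~\ref{thm:epoch} on it, with fresh random bits. It queues the arriving updates and processes them once the initialization is done. Instance $j$ provides the output at times $t_{j+1}\le t<t_{j+2}$. A separate instance, built during preprocessing, provides the output before time $t_1$.

If $N_{t_j}<16/\varepsilon$, we do not build instance $j$. At each time that it would serve, we run Theorem~\ref{thm:epoch} from scratch on the current graph. The preprocessing instance is treated in the same way. If the graph has no edges, we output empty sets.

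\begin{lemma}[Correctness]\label{lem:correct}
If instance $j$ is built, it receives at most $\varepsilon N_{t_j}$ directed edge updates.
\end{lemma}
\begin{proof}
Let $N=N_{t_j}\ge16/\varepsilon$. Then $\tau_j\le3\varepsilon N/16$, so $N_{t_{j+1}}\le N+4\tau_j\le2N$ and $\tau_{j+1}\le5\varepsilon N/16$. The instance receives at most $2(\tau_j+\tau_{j+1})\le\varepsilon N$ directed updates.
\end{proof}

\begin{lemma}[Worst-Case Runtime]\label{lem:time}
With $\Ot(1/\phi^2)$ work per update, the output is up to date at all times.
\end{lemma}
\begin{proof}
Initializing instance $j$ costs $B=\Ot(N_{t_j}/\phi)$, and each update adds at most $u=\Ot(1/\phi^2)$ work to its queue. The worker spends $B/\tau_j+u$ time per update, so its queue is empty at time $t_{j+1}$. From then on it needs time $u$ per update. Since $\tau_j\ge\varepsilon N_{t_j}/8$, we have $B/\tau_j=\Ot(1/(\varepsilon\phi))=\Ot(1/\phi^2)$.

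If instance $j$ is not built, then $\tau_j\le2$ and $\tau_{j+1}\le3$. The volume therefore stays below $16/\varepsilon+20=\Ot(1/\phi)$ while it would serve, and a computation from scratch costs $\Ot(1/\phi^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:correct} and~\ref{lem:time}, the output at each time comes from an instance to which Theorem~\ref{thm:epoch} applies. Its only failure event is that its witness is not expanding. The snapshot is fixed before the random bits of the instance are drawn, so this event has probability at most $n^{-C}$ whatever the adversary sees. The set $S$ is either stored explicitly or is a union of level lists, which gives the query bounds.
\end{proof}

\section{Applications and a Lower Bound}

\begin{proof}[Proof of Corollary~\ref{cor:cond}]
Run Theorem~\ref{thm:main} for each threshold $\min\{1,2^i\phi_0\}$, $i\ge0$. Output the non-trivial set with the smallest threshold. Every threshold of at least $\alpha\Phi(G)$ yields a non-trivial set, which gives the bound. If no threshold does, then $\Phi(G)>1/\alpha$. In that case any non-isolated vertex forms a cut of conductance at most $1<\alpha\Phi(G)$.
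\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prune}]
Let $U$ induce a $2\phi$-expander, with volumes measured in $G$. In one direction, at most $\phi\mu(S)$ edges cross between $S$ and $V\setminus S$. So one of the two sides has volume at most $\mu(S)/2$ inside $U$, and hence volume at least $\mu(S)/2$ outside $U$. This proves $\mu(S)\le2\prune_{2\phi}(G)$. The statement about $P$ now follows from Theorem~\ref{thm:epoch}.

For the remaining inequality, put $\phi'=\phi/(2\alpha)$ and start with $U=V$. While the removed volume $R$ is at most $\vol(V)/3$, look for $X\subseteq U$ with $\vol(X)\le\vol(U)/2$ that has fewer than $\phi'\vol(X)$ edges to $U\setminus X$, or fewer than $\phi'\vol(X)$ edges from $U\setminus X$. If such a set exists, remove it from $U$ and add it to a set $O$ in the first case, or to a set $I$ otherwise. If none exists, stop. At the end, $R\le2\vol(V)/3$. Either $U$ induces a $\phi'$-expander or $\vol(V)<3R$, so $\prune_{\phi'}(G)\le3R$.

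Consider an edge leaving $O$. If it enters a piece of $I$ that was removed before its tail, it was counted at that removal. Otherwise it was counted when its tail was removed. Thus $\out(O)\le\phi'R$, and symmetrically $\inn(I)\le\phi'R$. Let $Y$ be whichever of $O$ and $I$ has larger volume. Then $\vol(Y)\ge R/2$ and $\vol(V\setminus Y)\ge\vol(V)/3\ge R/2$. So $Y$ is $(\phi/\alpha)$-sparse, and Theorem~\ref{thm:main} gives $R\le2\mu(Y)\le2\alpha\mu(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
We use the OuMv problem. A Boolean $k\times k$ matrix $A$ is preprocessed in polynomial time, and then $k$ pairs of Boolean vectors $(u,v)$ arrive online. For each pair one must decide whether $u^\top Av>0$. Under the OMv conjecture, this cannot be done in total time $O(k^{3-\eta})$ with error probability at most $1/3$ \cite{HKNS15}.

Take vertices $s,t,a_1,\dots,a_k,b_1,\dots,b_k$. Add the edge $(a_i,b_j)$ whenever $A_{ij}=1$, an edge from every other vertex to $s$, and an edge from $t$ to every other vertex. Given $(u,v)$, insert $(s,a_i)$ for each $u_i=1$ and $(b_j,t)$ for each $v_j=1$. Delete these edges after reading the answer.

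The graph is strongly connected exactly when $s$ reaches $t$, that is, when $u^\top Av>0$. It has at most $9k^2$ edges and no isolated vertex. So its conductance is greater than $\phi=1/(10k^2)$ if it is strongly connected, and zero otherwise. There are $O(k^2)$ updates in total, and the assumed algorithm would process them in time $k^{3-2\eta+o(1)}$, a contradiction.
\end{proof}

\end{document}
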